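\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Zp}{\Z^n_{\mathrm{prim}}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Equidistribution of orthogonal lattices on hypersurfaces of any degree}
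\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the lattices orthogonal to the primitive solutions of $F(x)=N$ equidistribute, independently of the direction of $x$, for every non-singular form $F$ of degree $d\ge2$ in $n\ge 500d^32^d$ variables. Earlier results of this kind concern quadrics and use their group of symmetries. We also show that, for $n\ge120$, the Hecke points indexed by a smooth hypersurface of any fixed degree $d\ge 2$ in $\PP^{n-1}(\Fp)$ equidistribute as $p\to\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Maass's Problem}

A primitive vector $x\in\Z^n$ determines a lattice $\Lambda_x=\Z^n\cap x^\perp$ of rank $n-1$. Its \emph{shape}, i.e., its class up to similarity, lies in a space $\cS_{n-1}$ with a natural probability measure. The study of the distribution of such shapes goes back to Maass \cite{Ma56,Ma59} in the 1950's. When $x$ runs over all primitive vectors in a large ball, they equidistribute, see Schmidt \cite{Sc98}. Marklof \cite{Mar10} proved a refinement by homogeneous dynamics and deduced a limit law for Frobenius numbers.

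The problem is much harder when $x$ is confined to a hypersurface
\begin{equation}\label{Eq}
F(x)=N.
\end{equation}
For spheres, Aka, Einsiedler \& Shapira \cite{AES1,AES2} proved the joint equidistribution of the direction of $x$ and the shape of $\Lambda_x$, under congruence conditions on $N$ if $n\le5$. Einsiedler, R\"uhr \& Wirth \cite{ERW19} removed these conditions for $n=4,5$ and obtained a rate. Bersudsky \& Shapira \cite{BeS} treated other quadrics. In all these works, the orthogonal group of $F$ arranges the solutions into periodic orbits on a homogeneous space.

A non-singular form of degree $d\ge3$ has only finitely many linear symmetries. Its solutions are counted by the circle method (Birch \cite{Bi62}), which shows how they are distributed in real regions and in residue classes. But the shape of $\Lambda_x$ is continuous neither for the real nor for any $p$-adic topology, and to our knowledge its distribution has not been determined for any such form. We settle this problem in every degree, for a number of variables which exceeds that of Birch by a factor $O(d^2)$. The full statement is Theorem \ref{MainThm}. Here are two special cases.

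\begin{corollary}\label{MainCor}
Let $d\ge2$ and $n\ge500d^32^d$. The shape of $\Lambda_x$ equidistributes in $\cS_{n-1}$, and is asymptotically independent of $x/|x|$, in each of the following situations.
\begin{itemize}
\item[(1)] $x$ runs over the primitive positive solutions of $x_1^d+\dots+x_n^d=N$, and $N\to\infty$.
\item[(2)] $x$ runs over the primitive zeros of length at most $X$ of a fixed non-singular integral form of degree $d$ which has a non-trivial zero over every completion of $\mathbb{Q}$, and $X\to\infty$.
\end{itemize}
\end{corollary}

The dual of $\Lambda_x$ is the tangent lattice of $\PP^{n-1}$ at $x$. Hence (2) also belongs to Peyre's programme \cite{Pe18} on the lattices attached to rational points. In that programme, equidistribution was proved for Grassmannians by Browning, Horesh \& Wilsch \cite{BHW}.

\subsection{Hecke Points on a Hypersurface}

There is a parallel question modulo a prime $p$. The Hecke points
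$$\Delta_v=p^{1/n}(\Z^n+p^{-1}\Z v),\qquad v\in\PP^{n-1}(\Fp),$$
equidistribute in the space $\SL_n(\R)/\SL_n(\Z)$ of unimodular lattices as $p\to\infty$ \cite{COU01,GM03}. For $n=2$, Fouvry, Kowalski \& Michel \cite{FKM15} showed that the equidistribution survives weighting by trace functions. In particular it holds along algebraically defined sets of positive density. For larger $n$ one can ask about proper subvarieties, whose density is $O(1/p)$. A hyperplane such as $v_1=0$ fails to equidistribute. Theorem \ref{HeckeThm} says that smooth hypersurfaces of higher degree do equidistribute once $n\ge120$, whatever the degree.

\subsection{Separation of Variables}

Both results rest on one observation. Choose a primitive sublattice $L\ni x$ of rank $m\approx 7n/8$ whose image in $\Z^n/\Z x$ is spanned by short vectors. Write $x=\gamma y$, where $\gamma$ is a basis of $L$ and $y\in\Z^m$. The lattice $\Z^n/\Z x$ is an extension of $\Z^n/L$, which depends on $\gamma$, by $L/\Z x$, which essentially depends on $y$. The class of the extension is a point of a torus, and it mixes $\gamma$ and $y$ badly. However, a character of this torus is a matrix of rank at most $n-m$. It therefore sees $y$ only through $n-m$ small linear equations which $y$ satisfies. Once these equations are fixed, the variables separate, and $y$ still moves in a lattice of rank at least $3n/4$.

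We are left with sums of $\alpha(\gamma)\beta(y)e(\theta F(\gamma y))$ with arbitrary bounded coefficients. We average them over a family of translations of $\gamma$ and $y$, in the tradition of Vinogradov and Burgess, and remove the coefficients by Cauchy--Schwarz. The count which finishes the estimation is modelled on that of Birch \cite{Bi62}.

\begin{remark}
We prove no rate of convergence, and we have not optimized the number of variables. For spheres, the range of $n$ in \cite{AES2,ERW19} is far better than ours.
\end{remark}

\begin{remark}
Our results do not cover the lattice $\Z^n\cap\nabla F(x)^\perp$ for $d\ge3$, whose largest successive minimum was studied by Browning \& Sawin \cite{BrS}. The vectors $\nabla F(x)$ are too sparse for our method.
\end{remark}

\subsection{Organization of the Paper}

In \S 2 we state the two theorems and deduce the first one from two propositions. The bilinear estimation is carried out in \S 3, and the two propositions are proved in \S 4. The case of a finite field is treated in \S 5, which does not depend on \S 3. Three elementary counting lemmas are collected in \S 6.

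\section{Main Results and First Reductions}

\subsection{Notations and Main Results}

We use the following notations.
\begin{itemize}
\item $F$: a form of degree $d\ge 2$ in $n$ variables, \emph{non-singular} in the sense that $\nabla F$ vanishes only at the origin over an algebraic closure.
\item $|\cdot|$: the Euclidean norm; $\hat x=x/|x|$; $\|\cdot\|$: the distance to the nearest integer; $e(t)=e^{2\pi it}$.
\item $a_x$, for $0\ne x\in\R^r$: the element of $\SL_r(\R)$ which sends $x$ to $\hat x$ and is the scalar $|x|^{1/(r-1)}$ on $x^\perp$.
\item $H$: the stabilizer of $e_1$ in $\SL_n(\R)$; $H(\Z)=H\cap\SL_n(\Z)$.
\item $\widetilde\cY=\{g\in\SL_n(\R):|ge_1|=1\}$ and $\cY=\widetilde\cY/H(\Z)$. This is the space of unimodular lattices with a marked primitive vector of length one.
\item $\Theta(x)=a_xgH(\Z)\in\cY$ for $x\in\Zp$, where $g\in\SL_n(\Z)$ is any matrix with $ge_1=x$.
\item $m_u$: the invariant probability measure on the fibre $\kappa H/H(\Z)$ of $\cY$ above the unit vector $u=\kappa e_1$, $\kappa\in\SO(n)$. For a function $\Phi$ on $\cY$ we put $\overline\Phi(u)=\int\Phi\,dm_u$.
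\item $[L]\in\cS_r$: the shape of a lattice $L$ of rank $r$; $\overline\chi$: the mean of a function $\chi$ on $\cS_r$.
\end{itemize}
The dual of $a_x\Z^n$ meets $x^\perp$ in a multiple of $\Lambda_x$. Thus $[\Lambda_x]$ is a continuous function of $\Theta(x)$, and this function pushes every $m_u$ to the natural measure on $\cS_{n-1}$. The point $\Theta(x)$ also records $\hat x$ and the orthogonal grid of \cite{AES2}.

\begin{theorem}\label{MainThm}
Let $n\ge500d^32^d$ and let $F$ be a non-singular integral form. For every $w\in C_c(\R^n\setminus\{0\})$ and every bounded continuous function $\Phi$ on $\cY$,
$$\sum_{\substack{x\in\Zp\\F(x)=N}}w\Big(\frac xX\Big)\Big(\Phi(\Theta(x))-\overline\Phi(\hat x)\Big)=o(X^{n-d})$$
as $X\to\infty$, uniformly in $N\in\Z$.
\end{theorem}

\begin{theorem}\label{HeckeThm}
Fix $n\ge120$ and $d\ge2$. For each large prime $p$, let $V_p\subset\PP^{n-1}$ be defined by any non-singular form of degree $d$ over $\Fp$. Then the lattices $\Delta_v$, $v\in V_p(\Fp)$, equidistribute in $\SL_n(\R)/\SL_n(\Z)$ as $p\to\infty$.
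\end{theorem}

\begin{proof}[Proof of Corollary \ref{MainCor}]
In (1) put $X=N^{1/d}$. By the classical circle method (\cite[Chapter 2]{Va97} for (1), \cite{Bi62} for (2)) and M\"obius inversion, there are $\asymp X^{n-d}$ solutions. Moreover, the points $x/X$ equidistribute for the real density on the hypersurface. This density does not charge the origin or the boundary of the region considered. So we may approximate that region by continuous weights $w$ and apply Theorem \ref{MainThm}.
\end{proof}

\subsection{Setup}

Throughout the paper,
$$k=\lfloor n/8\rfloor,\qquad m=n-k,\qquad\text{so that }1/8\le k/m\le1/7,$$
and $\Z^m\subset\Z^n$ is spanned by $e_1,\dots,e_m$. In \S\S 2--4 we assume the hypotheses of Theorem \ref{MainThm}, $X$ is large, and implied constants may depend on $F$ and on the test functions.

For $\psi\in C_c^\infty(\widetilde\cY)$, we write $\Phi_\psi(g)=\sum_{h\in H(\Z)}\psi(gh)$ for its periodization. Given also $\chi\in C_c(\cS_m)$, define
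\begin{equation}\label{fDef}
f_{\psi,\chi}(x)=\sum_{\substack{g\in\SL_n(\Z)\\ge_1=x}}\psi(a_xg)\chi([g\Z^m]).
\end{equation}
Without the factor $\chi$ this would be $\Phi_\psi(\Theta(x))$. We shall often use that a unimodular lattice has $O_C(1)$ bases of norm at most $C$: if it has one, all its successive minima are $\asymp_C1$. In particular $f_{\psi,\chi}$ is bounded.

For $Q\ge1$, let $\fM(Q)$ be the set of $\theta\in\R/\Z$ with $|\theta-a/q|\le QX^{-d}$ for some fraction $a/q$ with $q\le Q$. Its measure is $O(Q^3X^{-d})$.

\begin{proposition}\label{Minor}
Let $w\in C_c^\infty(\R^n\setminus\{0\})$, and let $f=1$ or $f=f_{\psi,\chi}$. If $1\le Q\le X^{1/80}$ and $\theta\notin\fM(Q)$, then
$$S_f(\theta):=\sum_{x\in\Zp}w(x/X)f(x)e(\theta F(x))\ll X^nQ^{-99d}.$$
\end{proposition}

\begin{proposition}\label{Major}
For fixed $W\in C_c(\R^n\setminus\{0\})$, $M\ge1$ and $b\in\Z^n$, we have
$$\sum_{\substack{x\in\Zp\\x\equiv b\bmod M}}W(x/X)\Big(f_{\psi,\chi}(x)-\overline\chi\,\overline{\Phi_\psi}(\hat x)\Big)=o(X^n).$$
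\end{proposition}

These are proved in \S\ref{MinorSec} and \S\ref{MajorSec} respectively.

\subsection{Proof of Theorem \ref{MainThm}}

Suppose first that $w$ is smooth and non-negative, and write
$$\langle f,\nu\rangle=X^{-n}\sum_{x\in\Zp}w(x/X)f(x)\nu(x).$$
Fix an integer $Q\ge 1$ and put $M=Q!$. We compare the two non-negative functions
$$\nu(x)=X^d\,1_{F(x)=N},\qquad\nu_Q(x)=M^2\,1_{F(x)\equiv N\bmod M}\;\varphi\Big(M\frac{F(x)-N}{X^d}\Big),$$
where $\varphi(t)=(\sin\pi t)^2/(\pi t)^2$. They are of the form $X^d\int_0^1\omega(\theta)e(\theta(F(x)-N))\,d\theta$, with respectively
$$\omega=1\qquad\text{and}\qquad\omega(\theta)=\sum_{a\in\Z}\max\Big(0,1-\frac{X^d}M\Big|\theta-\frac aM\Big|\Big).$$
The second multiplier takes values in $[0,1]$ and is at least $1-Q/M$ on $\fM(Q)$. We use the trivial bound for $S_f$ on $\fM(Q)$, and Proposition \ref{Minor} on the sets $\fM(2Q')\setminus\fM(Q')$ and outside $\fM(X^{1/80})$. For $f$ as in that proposition, this gives
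\begin{equation}\label{Compare}
\langle f,\nu\rangle-\langle f,\nu_Q\rangle\ll\frac{Q^4}{Q!}+\frac1Q+X^{-d/5}.
\end{equation}
In the same way $X^{d}\int_0^1|S_1|\ll X^n$, so that, with a constant independent of $Q$ and $N$,
\begin{equation}\label{Mass}
\langle1,\nu\rangle+\langle1,\nu_Q\rangle\ll1.
\end{equation}
By (\ref{Mass}) and uniform approximation, it is indeed enough to treat smooth $w\ge0$.

Subtracting $\overline\Phi$ and rescaling, we may assume $\overline\Phi=0$ and $|\Phi|\le1$. Let $\epsilon>0$. Choose $\psi\ge0$ and $\chi$ such that
$$0\le\Phi_\psi\le1,\qquad\overline{\Phi_\psi}\ge1-\epsilon,\qquad0\le\chi\le1,\qquad\overline\chi\ge1-\epsilon.$$
Choose a smooth $\Phi_1$ with $|\Phi-\Phi_1|\le\epsilon$ on the support of $\Phi_\psi$. Put $f_0=f_{\psi,\chi}$ and $f_1=f_{\psi\Phi_1,\chi}=(\Phi_1\circ\Theta)f_0$. Since $0\le f_0\le1$,
$$|\langle\Phi\circ\Theta,\nu\rangle|\le|\langle f_1,\nu\rangle|+\langle1-f_0,\nu\rangle+O(\epsilon).$$
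By (\ref{Compare}), if $Q$ is large in terms of these choices, we may replace $\nu$ by $\nu_Q$ on the right at the cost of $\epsilon$.

Now apply Proposition \ref{Major} in each class modulo $M$, with $W(\xi)=w(\xi)\varphi(M(F(\xi)-NX^{-d}))$. These functions form a relatively compact family, so the error is uniform in $N$. We have $|\overline{\Phi_\psi\Phi_1}|\le2\epsilon$ and $1-\overline\chi\,\overline{\Phi_\psi}\le2\epsilon$. Hence
$$|\langle f_1,\nu_Q\rangle|+\langle1-f_0,\nu_Q\rangle\le4\epsilon\langle1,\nu_Q\rangle+o(1).$$
We conclude by (\ref{Mass}), as $\epsilon$ is arbitrary.\qed

\section{Choices of Translations and Estimations}

Define
\begin{equation}\label{Param}
c=\Big\lfloor\frac n{4d}\Big\rfloor,\qquad B=X^{\frac k{m(n-1)}},\qquad Y=\frac XB,\qquad P=Y^{\frac1{m-1}}=BX^{\frac1{n-1}}.
\end{equation}
One checks that
\begin{equation}\label{ParamRel}
c\ge\frac n{5d}\ge100d^22^d,\qquad X^{1/8}\le P^k=B^n\le X^{1/6},\qquad B^{mn}Y^m=X^n.
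\end{equation}
Let $\fB$ be the symmetric integral $d$-linear form with $\fB(x,\dots,x)=d!F(x)$.

\subsection{A Weyl Inequality}

Let $\mu_Z$ be the law of the difference of two independent variables uniform on $\{0,\dots,Z-1\}$. Its atoms are at most $1/Z$, and
\begin{equation}\label{Fejer}
0\le\widehat\mu_Z(\theta)\ll(1+Z\|\theta\|)^{-2}.
\end{equation}

\begin{lemma}\label{Zero}
Let $\zeta_1,\dots,\zeta_d\in\Mat_{n\times2c}(\Z)$ and $t_1,\dots,t_{d-1}\in\Z^{2c}$ be random, with all entries independent. Suppose that, for $j<d$, the entries of $\zeta_j$ have law $\mu_Z$ and those of $t_j$ have law $\mu_{Z^c}$. Suppose that the entries of $\zeta_d$ are uniform on $[-2Z,2Z]\cap\Z$. Put $\xi=\fB(\zeta_1t_1,\dots,\zeta_{d-1}t_{d-1},\cdot)\in\Z^n$. Then
$$\Pr(\zeta_d^{\mathsf T}\xi=0)\ll Z^{-c^2}.$$
\end{lemma}

\begin{proof}
The $a\times b$ matrices of rank at most $i$ form a variety of codimension $(a-i)(b-i)$. So by Lemma \ref{SZ}, the rank of $\zeta_d$ is less than $c$ with probability $O(Z^{-c^2})$.

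Fix $\zeta_d$ of rank $r\ge c$, and consider the cone
$$\{(x_1,\dots,x_{d-1})\in\mathbb{C}^{n(d-1)}:\zeta_d^{\mathsf T}\fB(x_1,\dots,x_{d-1},\cdot)=0\}.$$
With $n-r$ further homogeneous equations we force $\fB(x_1,\dots,x_{d-1},\cdot)=0$, and with $n(d-2)$ more we force $x_1=\dots=x_{d-1}$. As $F$ is non-singular, only the origin remains. So the cone has codimension at least $r\ge c$.

Given the $t_j$, the coordinates of the vectors $\zeta_jt_j$ are independent. Each is the difference of two independent copies of one variable, so its largest atom is at $0$. Call this atom $\rho(t_j)$. By Lemma \ref{SZ}, the probability of lying on the cone is
$$\ll\EE\max_j\rho(t_j)^c\ll\EE\,\rho(t_1)^c=\Pr(\zeta't_1=0),$$
where $\zeta'$ consists of $c$ rows of $\zeta_1$. Splitting according to the rank $i$ of $\zeta'$, this is
$$\ll\sum_{i=0}^cZ^{-(c-i)(2c-i)}Z^{-ci}\ll Z^{-c^2}.\qedhere$$
\end{proof}

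For an integer $Z\ge1$, put $Z_1=\dots=Z_{d-1}=Z^c$ and $Z_d=Z^{3cd}$. We let $\EE_Z$ denote the expectation over $\zeta=(\zeta_1,\dots,\zeta_d)$ and $t=(t_1,\dots,t_d)$, where $\zeta_j\in\Mat_{n\times2c}(\Z)$, $t_j\in\Z^{2c}$, and all entries are independent with the following laws:
\begin{itemize}
\item those of $\zeta_1$ are uniform on $\{0,\dots,Z-1\}$, and those of $t_1$ have law $\mu_{Z_1}$;
\item for $j\ge2$, those of $\zeta_j$ have law $\mu_Z$, and those of $t_j$ are uniform on $\{0,\dots,Z_j-1\}$.
\end{itemize}

\begin{lemma}\label{Weyl}
Let $1\le Q\le X^{1/80}$ and $\theta\notin\fM(Q)$. There are positive integers $Z\le Q^{1/(cd)}$ and $T_j\le X/(ZZ_j)$, $1\le j\le d$, with the following property. Let $x_0,\lambda\in\R^n$, $s_j\in\R^{2c}$ and $\eta_j\in\Mat_{n\times2c}(\R)$ be arbitrary, and put
$$x=x_0+\sum_{j=1}^dx_j,\qquad x_j=T_j\zeta_jt_j+\zeta_js_j+\eta_jt_j.$$
Then, for all functions $\alpha,\beta$ bounded by $1$,
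$$\EE_Z\,\alpha(\zeta)\beta(t)e(\theta F(x)+\lambda\cdot x)\ll Q^{-100d}.$$
\end{lemma}

\begin{proof}
We may assume that $Q$ is large. Take $Z=\lfloor\delta Q^{1/(cd)}\rfloor$ with a small constant $\delta>0$, and write $R=Z^{cd}$, so that $Z_d=R^3$. For the moment the $T_j$ are arbitrary. Let $T=T_1\cdots T_d$, and let $I$ be the expectation to be bounded.

\emph{Step 1.} The polynomial $F(x)-\fB(x_1,\dots,x_d)$ is a sum of terms each of which omits one of $x_1,\dots,x_d$. Therefore the integrand is $e(\theta\fB(x_1,\dots,x_d))$ times a product of functions bounded by $1$, each independent of one of the $d$ variables $\zeta_1,t_2,\dots,t_d$. We apply Cauchy--Schwarz once in each of these variables (Gowers' box inequality, see \cite[Appendix B]{GT10}), and H\"older in the remaining ones. This gives
$$|I|^{2^d}\le\EE\,e\Big(\theta\fB\big(\zeta_1(T_1t_1+s_1),(T_2\zeta_2+\eta_2)t_2,\dots,(T_d\zeta_d+\eta_d)t_d\big)\Big),$$
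where now the entries of every $\zeta_j$ have law $\mu_Z$ and those of every $t_j$ have law $\mu_{Z_j}$.

By (\ref{Fejer}), the average over $t_1$ is a non-negative number independent of $s_1$ times a phase, and the phase is trivial when $s_1=0$. So the right hand side does not decrease if we delete $s_1$. The same argument with $\zeta_2,\dots,\zeta_d$ deletes $\eta_2,\dots,\eta_d$. Averaging over $t_d$, we get
$$|I|^{2^d}\ll\EE\prod_{i=1}^{2c}\big(1+R^3\|\theta T(\zeta_d^{\mathsf T}\xi)_i\|\big)^{-2},$$
with $\xi$ as in Lemma \ref{Zero}.

\emph{Step 2.} Cut $(\R/\Z)^{2c}$ into cubes of side $R^{-3}$. The suprema of the above product on these cubes have bounded sum. Fix $\xi$. By taking differences, the number of $\zeta_d$ for which $\theta T\zeta_d^{\mathsf T}\xi$ falls into a given cube is at most the number of matrices with entries in $[-2Z,2Z]$ for which all coordinates of $\theta T\zeta_d^{\mathsf T}\xi$ are within $R^{-3}$ of integers. Hence, with the laws of Lemma \ref{Zero},
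$$|I|^{2^d}\ll\Pr\big(\|\theta T(\zeta_d^{\mathsf T}\xi)_i\|\le R^{-3}\text{ for all }i\big).$$
The coordinates of $\zeta_d^{\mathsf T}\xi$ are $O(Z^{d+c(d-1)})$, hence at most $CR$ for a constant $C$. So there are two possibilities:
\begin{itemize}
\item[(a)] there is an integer $1\le r\le CR$ with $\|\theta Tr\|\le R^{-3}$;
\item[(b)] there is no such $r$, and then Lemma \ref{Zero} and (\ref{ParamRel}) give $I\ll Z^{-c^2/2^d}\ll Q^{-100d}$.
\end{itemize}

\emph{Step 3.} Let each $T_j$ run over the powers of $2$ up to $X/(ZZ_j)$. Then $T$ runs over all powers of $2$ up to some $T_*\gg X^dR^{-4}$. Suppose that (a) holds for all of them.

The case $T=1$ gives $\theta=a/q+\eta$ with $q\le CR$ and $|\eta|\le R^{-3}$. Assume that $T|\eta|\le R^{-3}$ for some $T<T_*$, and let $r$ be given by (a) for $2T$. Then $2Tr|\eta|\le2CR^{-2}$, so
$$\|2Tra/q\|\le R^{-3}+2CR^{-2}<1/q.$$
Thus $2Tra/q$ is an integer, and $2T|\eta|\le2Tr|\eta|=\|2Tr\theta\|\le R^{-3}$. By induction, $|\eta|\le R^{-3}/T_*\ll RX^{-d}$. If $\delta$ is small, this contradicts $\theta\notin\fM(Q)$. So (b) holds for some choice of the $T_j$.
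\end{proof}

\subsection{Bilinear Sums along a Sublattice}

\begin{proposition}\label{Bilinear}
Let $z\in\Mat_{j\times m}(\Z)$ have rank $j\le k$ and $|z|\le P^2$, and let $\cL=\Z^m\cap\ker z$. Let $\alpha$ be a bounded function on the $\gamma\in\Mat_{n\times m}(\Z)$ with $|\gamma|\ll B$. Let $\beta$ be a bounded function on the $y$ in one coset of $\cL$ in $\Z^m$ with $|y|\ll Y$. If $1\le Q\le X^{1/80}$ and $\theta\notin\fM(Q)$, then
$$\sum_{\gamma,y}\alpha(\gamma)\beta(y)e(\theta F(\gamma y))\ll\frac{B^{mn}Y^{m-j}}{\covol\cL}\,Q^{-100d}.$$
\end{proposition}

\begin{proof}
Take $Z$ and $T_1,\dots,T_d$ from Lemma \ref{Weyl}. By (\ref{ParamRel}), $Z\le B^{1/2}$. We construct integral matrices $\sigma$ of size $2cd\times m$ and $\tau$ of size $m\times2cd$, the columns of $\tau$ lying in $\cL$, such that
\begin{equation}\label{Dual}
\sigma\tau=\mathrm{diag}(T_1I_{2c},\dots,T_dI_{2c}).
\end{equation}

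The rank of $\cL$ is at least $3n/4$, while $2cd\le n/2$. Choose orthonormal vectors $u_1,\dots,u_{2cd}$ in $\R\cL$, and put $\cL_0=\cL$. Using Lemma \ref{Prim}, choose successively
$$\sigma_i=(B/Z)u_i+O(B^{1/3})\in\Z^m$$
such that $y\mapsto\sigma_i\cdot y$ maps $\cL_{i-1}$ onto $\Z$, and let $\cL_i\subset\cL_{i-1}$ be the kernel. The lemma applies because each $\cL_i$ is primitive, of rank at least $n/4$, and
$$\covol\cL_i\ll P^{2k}B^{2cd}\le X^{5/12}.$$
For a sublattice of $\Z^m$, the successive minima and the covering radius are $O$ of the covolume, so they satisfy the same bound.

The matrix $\sigma$ with rows $\sigma_i$ maps $\cL$ onto $\Z^{2cd}$, with kernel $\cL_{2cd}$. In the basis $(u_i)$, its restriction to the span of the $u_i$ is $(B/Z)(I+o(1))$. So each $v\in\Z^{2cd}$ has a preimage in $\R\cL$ of length $O(|v|Z/B)$, and hence one in $\cL$ of length $O(|v|Z/B+X^{5/12})$. This gives $\tau$ satisfying (\ref{Dual}), whose $i$-th block of $2c$ columns has norm
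$$\ll T_iZ/B+X^{5/12}\ll Y/Z_i.$$

Extend $\alpha$ and $\beta$ by zero. For $(\zeta,t)$ in the support of $\EE_Z$, we have $|\zeta\sigma|\ll B$, $|\tau t|\ll Y$ and $\tau t\in\cL$. The sum is unchanged by the translation $(\gamma,y)\mapsto(\gamma+\zeta\sigma,y+\tau t)$, so it equals
$$\sum_{|\gamma|\ll B}\ \sum_{|y|\ll Y}\EE_Z\,\alpha(\gamma+\zeta\sigma)\beta(y+\tau t)\,e\big(\theta F((\gamma+\zeta\sigma)(y+\tau t))\big),$$
with $y$ in the given coset. By (\ref{Dual}),
$$(\gamma+\zeta\sigma)(y+\tau t)=\gamma y+\zeta(\sigma y)+(\gamma\tau)t+\sum_{i=1}^dT_i\zeta_it_i.$$
So Lemma \ref{Weyl} bounds each expectation. There are $O(B^{mn})$ values of $\gamma$ and $O(Y^{m-j}/\covol\cL)$ values of $y$.
\end{proof}

\section{Global Estimations}

\subsection{Minor Arcs}\label{MinorSec}

We prove Proposition \ref{Minor}.

\subsubsection{The Constant Function}

Write $S_1=\sum_\ell\mu(\ell)\sum_{x\in\ell\Z^n}w(x/X)e(\theta F(x))$. The terms $\ell>Q$ contribute $O(X^nQ^{1-n})$. For $\ell\le Q$, the function $w(x/X)1_{\ell\Z^n}(x)$ on $\Z^n$ is a superposition of characters $e(\lambda\cdot x)$ of bounded total mass. Translate $x$ by $\sum_jT_j\zeta_jt_j=O(X)$, average, and apply Lemma \ref{Weyl} for each $|x|\ll X$. Each $\ell$ contributes $O(X^nQ^{-100d})$, which is enough.

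\subsubsection{Parametrization}\label{ParSec}

Now let $f=f_{\psi,\chi}$. For each oriented primitive sublattice $L\subset\Z^n$ of rank $m$, fix a positively oriented reduced basis $\gamma=\gamma(L)\in\Mat_{n\times m}(\Z)$. A matrix $g\in\SL_n(\Z)$, with $L=g\Z^m$ oriented by $g$, is written uniquely as
$$g=(\gamma g',\ \gamma^\perp+\gamma E).$$
Here $g'\in\SL_m(\Z)$, and $\gamma^\perp$ is a basis of the orthogonal projection of $\Z^n$ to $L^\perp$ with $\det(\gamma,\gamma^\perp)>0$. The matrix $E$ runs over a coset $E_0+\Mat_{m\times k}(\Z)$, where the real matrix $E_0$ depends only on $(\gamma,\gamma^\perp)$. Conversely, all such data give an element of $\SL_n(\Z)$.

Put $y=g'e_1$, so that $x=ge_1=\gamma y$. We introduce the normalized variables
$$\tilde\gamma=\gamma/B,\qquad\tilde\gamma^\perp=X^{\frac1{n-1}}\gamma^\perp,\qquad\tilde y=y/Y,\qquad h'=a_yg',\qquad E'=g'^{-1}E,$$
and $\tilde x=x/X=\tilde\gamma\tilde y$. Then
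\begin{equation}\label{axg}
a_xg=\big(Jh',\ |\tilde x|^{\frac1{n-1}}\tilde\gamma^\perp+Jh'E'\big),\qquad J:=a_x\gamma a_y^{-1}.
\end{equation}
By the last identity in (\ref{Param}),
$$J=\hat x\hat y^{\mathsf T}+|\tilde y|^{-\frac1{m-1}}\Big(|\tilde x|^{\frac1{n-1}}(I-\hat x\hat x^{\mathsf T})+X^{-\frac n{n-1}}|\tilde x|^{-1}\hat x\hat x^{\mathsf T}\Big)\tilde\gamma\,(I-\hat y\hat y^{\mathsf T}).$$

Suppose that $g$ contributes to $S_f$. Then $|x|\asymp X$ and $a_xg$ lies in a fixed compact subset of $\SL_n(\R)$. So $\covol(a_xL)\asymp1$, which means $\covol L\asymp X^{k/(n-1)}=B^m$. As $\chi$ has compact support, all singular values of $\tilde\gamma$ are $\asymp1$, whence $|\tilde y|\asymp1$. In this region $J$ is a smooth function of $(\tilde\gamma,\tilde y)$, with derivatives bounded uniformly in $X$. Its singular values are bounded and their product is $\covol(a_xL)$, so they are $\asymp1$. Since $\tilde\gamma^\perp$ is orthogonal to the image of $J$, (\ref{axg}) shows that $h'$, $\tilde\gamma^\perp$ and $E'$ are bounded.

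Extend $\psi$ to a function in $C_c^\infty(\Mat_n(\R))$ and insert smooth cut-offs. For all $g$ with $\chi([L])\ne0$, we obtain
$$w(x/X)\psi(a_xg)=\Psi_X(\tilde\gamma,\tilde\gamma^\perp,\tilde y,h',E'),$$
where the functions $\Psi_X$ have a common compact support and uniformly bounded derivatives of each order.

\subsubsection{Separation}\label{SepSec}

Apply Poisson summation to the sum over $E'\in g'^{-1}E_0+\Mat_{m\times k}(\Z)$, and Fourier inversion to the other four variables of $\Psi_X$. This writes $S_f(\theta)$ as a superposition of sums
\begin{equation}\label{SA}
S_A=\sum_{\gamma,\gamma^\perp}\sum_{g'}\alpha(\gamma,\gamma^\perp)\beta(g')\,e\big(\tr(Ag'^{-1}E_0)\big)\,e(\theta F(\gamma y)),\qquad A\in\Mat_{k\times m}(\Z).
\end{equation}
The total mass attached to a given $A$ is $O_K((1+|A|)^{-K})$ for every $K$. The functions $\alpha,\beta$ are bounded and supported in the ranges found above. Now $\tilde\gamma^\perp$ and $h'$ are bounded bases of lattices of covolume $\asymp1$ determined by $\gamma$ and by $y$ respectively. So each $\gamma$ admits $O(1)$ matrices $\gamma^\perp$, and each $y$ admits $O(1)$ matrices $g'$. In particular $S_A\ll B^{mn}Y^m=X^n$, and the terms with $|A|>P^{1/2}$ are negligible.

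Let $|A|\le P^{1/2}$, and let $j\le k$ be the rank of $A$. Write $A=A_1A_0$, where the $j$ rows of $A_0$ form a reduced basis of the integral points in the row space of $A$. Then $|A_0|\ll|A|$. Since $g'^{-1}=h'^{-1}a_y$, the matrix $z=A_0g'^{-1}$ satisfies $|z|\ll|A|P$.

We split (\ref{SA}) according to $z$. For fixed $z$, the factor $e(\tr(A_1zE_0))$ depends only on $(\gamma,\gamma^\perp)$. Moreover $y$ satisfies $zy=A_0e_1$, so it lies in one coset of $\Z^m\cap\ker z$. The rows of $z$ extend to a basis of $\Z^m$, so this lattice has covolume $\det(zz^{\mathsf T})^{1/2}$. By Proposition \ref{Bilinear} and Lemma \ref{DetSum},
$$S_A\ll B^{mn}Y^{m-j}Q^{-100d}\sum_z\det(zz^{\mathsf T})^{-1/2}\ll(1+|A|)^{km}B^{mn}Y^{m-j}P^{j(m-1)}Q^{-100d}.$$
For $A=0$ there is a single term, with $j=0$. As $P^{m-1}=Y$, the right hand side is $(1+|A|)^{km}X^nQ^{-100d}$. Summing over $A$ proves Proposition \ref{Minor}.\qed

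\subsection{Major Arcs}\label{MajorSec}

We prove Proposition \ref{Major}. Apart from the factor $\chi$ and the congruence, it is the equidistribution statement underlying \cite{Mar10}. We use the thickening argument of Eskin \& McMullen \cite{EM93}.

Put $D_t=a_{te_1}^{-1}$, and $\mathbf n(v)=I+e_1v^{\mathsf T}$ for $v\perp e_1$. We need the equidistribution of expanding horospheres (see \cite[\S2]{KM96}). Let $\Gamma$ be a lattice in $\SL_r(\R)$, let $g_0\in\SL_r(\R)$ and $\phi\in L^1(\R^{r-1})$, and let $\Psi$ be bounded and continuous on $\SL_r(\R)/\Gamma$, with mean $\overline\Psi$. Then
\begin{equation}\label{Horo}
\int\phi(v)\Psi(D_t\mathbf n(v)g_0)\,dv\longrightarrow\overline\Psi\int\phi\qquad(t\to\infty).
\end{equation}

Let $G=\SL_n(\R)$, and let $\Gamma$ be the principal congruence subgroup of level $M$. For $g\in G$ and $x=ge_1$, put
$$\Xi(g)=W(x/X)\psi(a_xg)\chi([g\Z^m]).$$
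Normalize the Haar measure $dh$ by $\vol(H/H(\Z))=1$, and take $dg=dx\,dh$. Then $\vol(G/\SL_n(\Z))=\zeta(n)$, by Siegel's formula. The primitive vectors have density $1/\zeta(n)$ and are equally distributed among the primitive classes modulo $M$, on which $\SL_n(\Z)$ acts transitively. So it suffices to prove
\begin{align}
\int_G\Xi&=X^n\,\overline\chi\int W(\xi)\overline{\Phi_\psi}(\hat\xi)\,d\xi+o(X^n),\label{Vol}\\
\sum_{g\in g_0\Gamma}\Xi(g)&=\vol(G/\Gamma)^{-1}\int_G\Xi+o(X^n)\qquad(g_0\in\SL_n(\Z)).\label{Count}
\end{align}
We use the coordinates $g=\kappa D_th$, with $\kappa\in\SO(n)$ and $h=\mathbf n(v)h_0$, $h_0\in\SL_{n-1}(\R)\subset H$. Then $x=t\kappa e_1$ and $a_xg=\kappa h$.

\emph{Step 1.} The subspace $h_0\R^m$ contains $e_1$ and is stable under $D_t$ and $\mathbf n(v)$. Up to a scalar, these act on it as the corresponding elements of $\SL_m(\R)$, with $t$ replaced by a positive power of $t$. By (\ref{Horo}) with $r=m$,
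$$\int_H\psi(\kappa h)\chi([D_th\Z^m])\,dh\longrightarrow\overline\chi\,\overline{\Phi_\psi}(\kappa e_1).$$
This gives (\ref{Vol}).

\emph{Step 2.} Let $\varepsilon\in G$ be close to $I$. Write $\varepsilon\kappa=\kappa'b$, with $\kappa'\in\SO(n)$ close to $\kappa$, $b$ close to $I$, and $be_1=se_1$. Then
$$a_{\varepsilon x}\,\varepsilon\,a_x^{-1}=\kappa'D_s^{-1}(D_t^{-1}bD_t)\kappa^{-1},$$
which is close to $I$ uniformly for $t\ge1$. So $\Xi(\varepsilon g)-\Xi(g)$ is uniformly small. It vanishes for all but $O(X^n)$ elements $g\in\SL_n(\Z)$.

Average over $\varepsilon$ against a bump function of integral $1$ and unfold. Up to an arbitrarily small multiple of $X^n$, the sum in (\ref{Count}) becomes $\int_G\Xi\Psi$, where $\Psi\in C_c(G/\Gamma)$ has mean $\vol(G/\Gamma)^{-1}$. With $\Psi_0=\Psi-\overline\Psi$, it remains to show that, for each $\kappa$,
$$I(t):=\int_H\psi(\kappa h)\chi([D_th\Z^m])\Psi_0(\kappa D_th)\,dh\longrightarrow0.$$

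\emph{Step 3.} We remove $\chi$ by averaging along a unipotent direction, as in Venkatesh \cite{Ve10}. The element $\mathbf n(se_n)$ fixes $\Z^m$ pointwise, and
$$D_th\,\mathbf n(se_n)=\mathbf n\big(st^{\frac n{n-1}}v_0\big)D_th,\qquad v_0=h_0^{-\mathsf T}e_n.$$
Fix $R\ge1$. Replace $h$ by $h\,\mathbf n(se_n)$ and average over $0\le s\le Rt^{-n/(n-1)}$. This changes $\psi(\kappa h)$ by $o(1)$, so
$$I(t)\ll\int_H|\psi(\kappa h)|\,|\Psi_{R,v_0}(D_th)|\,dh+o(1),\qquad\Psi_{R,v_0}(g)=\frac1R\int_0^R\Psi_0(\kappa\,\mathbf n(sv_0)g)\,ds.$$
By (\ref{Horo}), the last integral over $H$ tends to $\int_H|\psi(\kappa h)|\,\|\Psi_{R,v_0}\|_1\,dh$. This tends to $0$ as $R\to\infty$, because a non-trivial unipotent flow on $G/\Gamma$ is ergodic. We obtain (\ref{Count}), and with it Proposition \ref{Major}.\qed

\section{Hypersurfaces over a Finite Field}

We prove Theorem \ref{HeckeThm}. In this section $n\ge120$, $F$ is a non-singular form over $\Fp$, and the implied constants do not depend on $F$ or $p$. We put
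$$B=p^{\frac1m-\frac1n}=p^{\frac k{mn}},\qquad K(v)=p\,1_{F(v)=0}-1.$$
The variable $y$ will now run over a whole projective space. This allows us to replace Weyl differencing by the Lang--Weil estimate, which is why the degree does not affect the number of variables.

\subsection{Bilinear Sums}

\begin{lemma}\label{Codim}
Let $U$ be a vector space of dimension $r$ over $\overline{\mathbb F}_p$, with $5\le r\le n$. Let $S\subset U$ be an irreducible cone of codimension $1$. The linear maps $\gamma:U\to\overline{\mathbb F}_p^{\,n}$ such that $F\circ\gamma$ vanishes on $S$ form a variety of codimension at least $r^2/4$.
\end{lemma}

\begin{proof}
Put $\rho=\lfloor r/2\rfloor$. The maps of rank at most $\rho$ have codimension $(n-\rho)(r-\rho)\ge r^2/4$. So it suffices to bound the tangent space at a point $\gamma$ of rank greater than $\rho$. It is contained in the kernel of the linear map
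$$\gamma'\longmapsto\big(s\mapsto\nabla F(\gamma s)\cdot\gamma's\big),$$
which takes values in the coordinate ring of $S$. The image is spanned by the products of linear forms with elements of the space $\mathcal G$ spanned by the functions $\partial_iF(\gamma s)$.

We have $\dim\gamma S\ge\rho$. Also $\nabla F$ is a finite morphism, since $F$ is non-singular and $d\ge2$. Hence $\dim\mathcal G\ge\rho$.

Take a smooth point $s_0\ne0$ of $S$. There are linear forms $\ell_0,\dots,\ell_{r-2}$ such that $\ell_0-1,\ell_1,\dots,\ell_{r-2}$ are local coordinates at $s_0$. Expand functions in power series, and consider their lowest monomials for a graded monomial order. Those of our linear forms make up the set $\{1,\ell_1,\dots,\ell_{r-2}\}$, and the elements of $\mathcal G$ have at least $\rho$ distinct ones. The multiples of $\{1,\ell_1,\dots,\ell_{r-2}\}$ by two distinct monomials have at most one element in common. So the image has dimension at least
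$$\rho(r-1)-\rho(\rho-1)/2\ge r^2/4.\qedhere$$
\end{proof}

\begin{proposition}\label{BilinearP}
There is $\delta=\delta(n)>0$ with the following property. Let $U\subset\Fp^m$ be a subspace of codimension at most $k$. Let $\alpha$ be a bounded function on the $\gamma\in\Mat_{n\times m}(\Z)$ with $|\gamma|\ll B$, and let $\beta$ be a bounded function on $\PP(U)$. Then
$$\sum_\gamma\sum_{y\in\PP(U)}\alpha(\gamma)\beta(y)K(\gamma y)\ll B^{mn}|\PP(U)|\,p^{-\delta}.$$
\end{proposition}

\begin{proof}
By Cauchy--Schwarz in $y$, it suffices to save a power of $p$ in the mean, over pairs of matrices with entries $O(B)$, of
$$C(\gamma,\gamma')=\frac1{|\PP(U)|}\Big|\sum_{y\in\PP(U)}K(\gamma y)K(\gamma'y)\Big|.$$
Let $\phi,\phi'$ be the restrictions of $F\circ\gamma,F\circ\gamma'$ to $U$, and let $r=\dim U\ge3n/4$. Restriction to $U$ is a surjective linear map on matrices, so it preserves codimensions under pull-back. We distinguish three cases.

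(1) The loci $\phi=0$, $\phi'=0$ and $\phi=\phi'=0$ are geometrically irreducible, of codimensions $1$, $1$ and $2$. A geometrically irreducible variety of dimension $e$ and bounded degree has $p^e+O(p^{e-1/2})$ points \cite{LW54}. Hence $C\ll p^{-1/2}$.

(2) We are not in case (1), but $\phi$ and $\phi'$ are non-zero and coprime. The codimensions are still $1$, $1$ and $2$, so $C\ll1$. Apply Bertini's irreducibility theorem \cite[Theorem 6.3]{Jo83} to the cone $F=0$ and to its product with itself. It shows that a generic pair $(\gamma,\gamma')$ is in case (1). The other pairs form a constructible set of bounded complexity, so they lie on a hypersurface of bounded degree. By Lemma \ref{SZ}, their proportion is $O(1/B)$.

(3) In the remaining case we use $C\le p^2$. Either $\phi'$ vanishes identically, and so on a fixed hyperplane, or $\phi$ vanishes on one of the at most $d$ components of $\phi'=0$. By Lemmas \ref{Codim} and \ref{SZ}, the proportion of such pairs is
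$$\ll B^{-r^2/4}\le p^{-9n/512}.$$
Since $n\ge120$, we have $9n/512>2.1$, and the proposition follows.
\end{proof}

\subsection{Separation}

For $\psi\in C_c^\infty(\SL_n(\R))$ and $\chi\in C_c(\cS_m)$, define
$$f_{\psi,\chi}(v)=\sum_g\psi(p^{1/n}g)\chi([\Z^n\cap g\R^m]),$$
where $g$ runs over the positively oriented bases of $\Z^n+p^{-1}\Z v$.

\begin{proposition}\label{MinorP}
We have $\sum_{v\in\PP^{n-1}(\Fp)}f_{\psi,\chi}(v)K(v)\ll p^{n-1-\delta}$.
\end{proposition}

\begin{proof}
Suppose $\psi(p^{1/n}g)\ne0$. The lattice $L=\Z^n\cap g\R^m$ has index $1$ or $p$ in $g\Z^m$. Since $\covol(g\Z^m)\asymp p^{-m/n}<1$, the index is $p$, and $\covol L\asymp B^m$. In particular $g\Z^n=\Z^n+g\Z^m$. With $\gamma$, $\gamma^\perp$ and $E_0$ as in \S\ref{ParSec}, we can therefore write uniquely
$$g=(\gamma C^{-1},\ \gamma^\perp+\gamma C^{-1}E'),\qquad C\in\Mat_m(\Z),\quad\det C=p,\quad E'\in CE_0+\Mat_{m\times k}(\Z).$$
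Conversely, all such data give a basis of $\Z^n+p^{-1}\Z v$ with $v=\gamma y$, where $y\in\PP^{m-1}(\Fp)$ is the kernel of $C$ modulo $p$.

The matrix $p^{1/n}g$ is a fixed smooth function of $\gamma/B$, $p^{1/n}\gamma^\perp$, $p^{-1/m}C$ and $E'$. If $g$ contributes, the singular values of $\gamma/B$ are $\asymp1$, and so all four variables are bounded. Each $\gamma$ admits $O(1)$ matrices $\gamma^\perp$. Each $y$ admits $O(1)$ matrices $C$, because the rows of $C$ form a basis of $\{u\in\Z^m:u\cdot y\equiv0\bmod p\}$.

As in \S\ref{SepSec}, Poisson summation in $E'$ and Fourier inversion reduce us to the sums
$$S_A=\sum_{\gamma,\gamma^\perp}\sum_C\alpha(\gamma,\gamma^\perp)\beta(C)\,e\big(\tr(ACE_0)\big)K(\gamma y),$$
with weights decaying rapidly in $A$. We may assume $|A|\le p^{1/n}$. Write $A=A_1A_0$ as before, with $A_0$ of rank $j\le k$, and split the sum according to $z=A_0C$.

There are $O((1+|A|)^{km}p^j)$ values of $z$. The $j\times j$ minors of $z$ are less than $p$ in absolute value and are not all zero, so $z$ has rank $j$ modulo $p$. For fixed $z$, the phase depends only on $(\gamma,\gamma^\perp)$, and $y$ lies in $\PP(\ker z)$. By Proposition \ref{BilinearP},
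$$S_A\ll(1+|A|)^{km}p^jB^{mn}p^{m-j-1-\delta}=(1+|A|)^{km}p^{n-1-\delta}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{HeckeThm}}

Let $\epsilon>0$. Choose $\psi\ge0$ whose periodization over $\SL_n(\Z)$ is at most $1$ and has mean at least $1-\epsilon$. By the equidistribution of all Hecke points \cite{COU01,GM03}, the average of this periodization over the $\Delta_v$, $v\in\PP^{n-1}(\Fp)$, is at least $1-\epsilon-o(1)$.

By Schmidt \cite{Sc98}, there are $\asymp T^n$ primitive sublattices of $\Z^n$ of rank $m$ and covolume at most $T$, and their shapes equidistribute in $\cS_m$. We saw that the relevant lattices $L$ have covolume $O(B^m)$. Each occurs for $O(p^{m-1})$ pairs $(v,g)$, and $B^{mn}p^{m-1}=p^{n-1}$. So if $0\le\chi\le1$ equals $1$ on a large enough compact set, then $f_0=f_{\psi,\chi}$ takes values in $[0,1]$ and has average at least $1-2\epsilon$ for large $p$.

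Let $\Phi$ be a smooth function on $\SL_n(\R)/\SL_n(\Z)$ with $|\Phi|\le1$. Then $\Phi(\Delta_v)f_0(v)=f_{\psi\Phi,\chi}(v)$. By \cite{LW54}, $|V_p(\Fp)|\sim p^{n-2}$. So Proposition \ref{MinorP} shows that the averages of $f_0$ over $V_p(\Fp)$ and over $\PP^{n-1}(\Fp)$ differ by $o(1)$, and likewise for $\Phi(\Delta_v)f_0(v)$. Hence the two averages of $\Phi(\Delta_v)$ differ by at most $4\epsilon+o(1)$. The second one tends to $\int\Phi$, and $\epsilon$ is arbitrary.\qed

\section{Appendix}

The first lemma is a standard form of the Schwartz--Zippel bound.

\begin{lemma}\label{SZ}
Let $\xi_1,\dots,\xi_r$ be independent random variables, each taking finitely many values in an algebraically closed field, with all atoms at most $\rho\le1$. Let $V$ be an algebraic set of codimension at least $e$, defined by polynomials of degree at most $D$. Then $\Pr(\xi\in V)\ll_{r,D}\rho^e$.
\end{lemma}

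\begin{proof}
We use induction on $r$. By B\'ezout's theorem we may assume that $V$ is irreducible of bounded degree. If the first coordinate is constant on $V$, we gain a factor $\rho$ and are left with a set of codimension at least $e-1$ in $r-1$ variables. Otherwise every slice on which the first coordinate is fixed has codimension at least $e$ in $r-1$ variables.
\end{proof}

\begin{lemma}\label{Prim}
Fix $0<\delta<1$, and let $X$ be large. Let $\cL\subset\Z^m$ be a primitive sublattice of rank $r\ge10$ and covolume at most $X$, and let $v_0\in\R^m$ with $|v_0|\le X$. Then there is $v=v_0+O(X^\delta)$ in $\Z^m$ such that $y\mapsto v\cdot y$ maps $\cL$ onto $\Z$.
\end{lemma}

\begin{proof}
Restriction $\Z^m\to\mathrm{Hom}(\cL,\Z)$ is onto. In the coordinates dual to a reduced basis of $\cL$, it reads $v\mapsto\sum v_ib_i$, where $b_1,\dots,b_m$ generate $\Z^r$ and have norm $O(X)$. Let the $v_i$ be independent, each uniform on $W=\lfloor X^\delta\rfloor$ consecutive integers next to the corresponding coordinate of $v_0$. We show that $\sum v_ib_i$ is primitive with positive probability.

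For each prime $\ell$, some $r$ of the $b_i$ form a basis modulo $\ell$. So $\ell$ divides $\sum v_ib_i$ with probability at most $(\lceil W/\ell\rceil/W)^r$. The primes $\ell\le W$ thus contribute at most $\sum_\ell\min(2/3,2/\ell)^{10}<1/2$.

For the primes $\ell>W$ we argue as in Ekedahl's sieve \cite{Ek91}. We may assume that $b_1,b_2$ are linearly independent. With probability $1-O(1/W)$, the vector $b=\sum_{i\ge2}v_ib_i$ is not parallel to $b_1$. A prime dividing $v_1b_1+b$ then divides a non-zero minor of $(b_1,b)$, of size $O(X^3)$. This leaves $O_\delta(1)$ primes $\ell>W$, and each of them which does not divide $b_1$ excludes at most one value of $v_1$. Finally, $b_1$ has $O_\delta(1)$ prime divisors $\ell>W$, each contributing at most $W^{-r}$. So the large primes contribute $O_\delta(1/W)$ in total.
\end{proof}

\begin{lemma}\label{DetSum}
If $1\le j\le m/2$ and $T\ge1$, the sum of $\det(zz^{\mathsf T})^{-1/2}$ over the $z\in\Mat_{j\times m}(\Z)$ of rank $j$ with $|z|\le T$ is $O(T^{j(m-1)})$.
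\end{lemma}

\begin{proof}
The number $\det(zz^{\mathsf T})^{1/2}$ is the product of the distances from each row to the span of the preceding rows. Fix the first $i<j$ rows, with span $V$. It suffices to show that
$$\sum_{v\in\Z^m\setminus V,\ |v|\le T}\mathrm{dist}(v,V)^{-1}\ll T^{m-1}.$$
For $1\le D\le T$, there are $O(T^iD^{m-i})$ vectors at distance at most $2D$. Summing over dyadic $D$, the distances at least $1$ contribute $O(T^{m-1})$. There remain $O(T^i)$ vectors. They are at distance $\gg T^{-i}$, since a non-zero exterior product of integral vectors has norm at least $1$. So they contribute $O(T^{2i})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AES1} M. Aka, M. Einsiedler and U. Shapira, \emph{Integer points on spheres and their orthogonal lattices}, Invent. Math. 206 (2016).

\bibitem{AES2} M. Aka, M. Einsiedler and U. Shapira, \emph{Integer points on spheres and their orthogonal grids}, J. London Math. Soc. 93 (2016).

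\bibitem{BeS} M. Bersudsky and U. Shapira, \emph{Linnik's problem in fiber bundles over quadratic homogeneous varieties}, preprint (2021).

\bibitem{Bi62} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962).

\bibitem{BHW} T. Browning, T. Horesh and F. Wilsch, \emph{Equidistribution and freeness on Grassmannians}, arXiv:2102.11552.

\bibitem{BrS} T. Browning and W. Sawin, \emph{Free rational points on smooth hypersurfaces}, arXiv:1906.08463.

\bibitem{COU01} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

\bibitem{ERW19} M. Einsiedler, R. R\"uhr and P. Wirth, \emph{Distribution of shapes of orthogonal lattices}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{Ek91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).

\bibitem{EM93} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

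\bibitem{FKM15} \'E. Fouvry, E. Kowalski and P. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015).

\bibitem{GM03} D. Goldstein and A. Mayer, \emph{On the equidistribution of Hecke points}, Forum Math. 15 (2003).

\bibitem{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{Jo83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{KM96} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem{LW54} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954).

\bibitem{Ma56} H. Maass, \emph{Spherical functions and quadratic forms}, J. Indian Math. Soc. 20 (1956).

\bibitem{Ma59} H. Maass, \emph{\"Uber die Verteilung der zweidimensionalen Untergitter in einem euklidischen Gitter}, Math. Ann. 137 (1959).

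\bibitem{Mar10} J. Marklof, \emph{The asymptotic distribution of Frobenius numbers}, Invent. Math. 181 (2010).

\bibitem{Pe18} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, arXiv:1806.11437.

\bibitem{Sc98} W. M. Schmidt, \emph{The distribution of sublattices of $\Z^m$}, Monatsh. Math. 125 (1998).

\bibitem{Va97} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Ve10} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\end{thebibliography}

\end{document}
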